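\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\qed}{\null\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\def\sep{{\rm sep}}
\def\eirr{e_{\rm irr}}

\begin{document}

\title{{\Large\bf Root separation with exponent $3d/4$ for irreducible\\ and for monic irreducible polynomials}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every degree $d\ge 4$ we construct irreducible integer polynomials of
arbitrarily large height $H$ with two roots at distance less than
$H^{-3d/4+c}$, where $c=3/2$ for even $d$ and $c=13/4$ for odd $d$.
With $c=25/4$ and $d\ge6$, they can be taken monic. The earlier exponents,
due to Bugeaud and Dujella, were $d/2+O(1)$ in both problems.
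\end{abstract}

\section{Introduction}

Let $P(x)$ be an integer polynomial of degree $d\ge2$ without multiple roots.
We write $H(P)$ for its height, that is, the largest modulus of a coefficient,
and $\sep(P)$ for the least distance between two of its roots. As in \cite{BM2}, put
$$
e(d)=\limsup_{\deg P=d,\ H(P)\to\infty}\frac{-\log\sep(P)}{\log H(P)} .
$$
Restricting $P$ to irreducible polynomials defines $\eirr(d)$, and restricting it
to monic irreducible polynomials defines $\eirr^*(d)$. These exponents measure
how close two conjugate algebraic numbers, respectively two conjugate algebraic
integers, can be.

By Mahler's inequality \cite{Mah}, all three exponents are at most $d-1$.
Evertse \cite{Ev} and Sch\"onhage \cite{Sch} showed that $\eirr(3)=2$. For $d\ge4$,
after work of Bugeaud and Mignotte \cite{BM1,BM2} and of Beresnevich, Bernik and
G\"otze \cite{BBG}, Bugeaud and Dujella \cite{BD1} proved
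\begin{equation}\label{old}
\eirr(d)\ge \frac d2+\frac{d-2}{4(d-1)} .
\end{equation}
The later improvements that we know of in the literature use reducible polynomials.
They are the bound $e(d)\ge(2d-1)/3$ of Bugeaud and Dujella \cite{BD2}, and the bounds
$e(4)\ge5/2$ of Badziahin and $e(5)\ge22/7$ of Pejkovi\'c; see \cite[Section 4]{Bu}.

Our first result raises the coefficient of $d$ in (\ref{old}) from $1/2$ to $3/4$.

\begin{theorem}\label{t1}
We have
\begin{align*}
\eirr(d)&\ge \frac{3d}{4}-\frac32+\frac3d &&\mbox{for even $d\ge4$},\\
\eirr(d)&\ge \frac{3d}{4}-\frac{13}{4}+\frac{18}{3d+5} &&\mbox{for odd $d\ge5$}.
\end{align*}
\end{theorem}

This is stronger than (\ref{old}) for every $d\ge4$ except $d=5,7,9,11$, where it
gives nothing new. For $d=4,6,8,13$, the values
$$
13/6,\quad 16/5,\quad 59/14,\quad 323/48
\qquad\mbox{become}\qquad
9/4,\quad 7/2,\quad 39/8,\quad 76/11 .
$$

For algebraic integers, it is shown in \cite{BD2} that
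$$
\eirr^*(d)\ge \frac d2-\frac14\qquad (d\ge4),
$$
and the reducible monic polynomials of that paper have exponent $2d/3-O(1)$.
We show that the requirement of being monic changes only the constant term in
Theorem~\ref{t1}.

\begin{theorem}\label{t2}
We have
$$
\eirr^*(d)\ge\frac{3d-21}{4}\quad\mbox{for even $d\ge6$},\qquad
\eirr^*(d)\ge\frac{3d-25}{4}\quad\mbox{for odd $d\ge7$}.
$$
\end{theorem}

In these two theorems the degree is fixed and the height tends to infinity.
The coefficient $3/4$ is also reached when no relation between degree and height
is imposed.

\begin{theorem}\label{t3}
For every $\varepsilon>0$ there is $C(\varepsilon)$ with the following property.
Whenever $d\ge C(\varepsilon)$ and $H\ge C(\varepsilon)$, some non-zero integer
polynomial of degree at most $d$, with height and Mahler measure at most $H$, has a
non-real root $\alpha$ such that
$$
|\alpha-\overline\alpha|\le H^{-(3/4-\varepsilon)d}.
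$$
\end{theorem}

In particular, the minimal polynomial of $\alpha$ has degree at most $d$, Mahler
measure at most $H$, and two roots this close.

All our polynomials are values of the quadratic form
$$
\Delta(u_1,u_2,u_3)=u_1^2+u_2^2+u_3^2-2u_1u_2-2u_2u_3-2u_3u_1
$$
at three conjugate arguments. When $u_1$ is tiny, $\Delta$ is a slightly perturbed
square; perturbing a square is also the mechanism of \cite{BM1,BD1}. The choice of
$\Delta$ is suggested by the plane curves $\Delta(X^n,Y^n,Z^n)=0$ of Persson
\cite{Pe}, which have degree $2n$ and $3n$ singular points of type $A_{n-1}$.
For even $d$ the arguments are conjugate under the Galois group of a cubic number
field, and we borrow the change of basis used for cubics in \cite{Ev,Sch}.
For odd $d$, and for Theorem~\ref{t2}, they are built from the roots of a cubic
equation over $\Q[t,x]$. This equation has to be chosen so as to control the parity
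of the degree and the leading coefficient, since one cannot adjust an irreducible
polynomial by multiplying it by further factors.

We prove no upper bound. Some evidence that $3/4$ is the right coefficient comes
from the theorem of Gusein-Zade and Nekhoroshev \cite{GN} that a singular point of
type $A_k$ on a plane curve of degree $n$ satisfies $k\le 3n^2/4+O(n)$.

\section{Two auxiliary results}

The form $\Delta$ is symmetric in its arguments and non-degenerate. In particular,
it does not vanish identically on any two-dimensional subspace. We write
$\langle\cdot,\cdot\rangle$ for the symmetric bilinear form with
$\langle u,u\rangle=\Delta(u)$. We have
\begin{equation}\label{delta}
\Delta(u_1,u_2,u_3)=(u_2-u_3)^2-u_1(2u_2+2u_3-u_1).
\end{equation}

\begin{lemma}\label{zeros}
There is an absolute constant $\delta_0>0$ with the following property. Let
$u_1,u_2,u_3$ be holomorphic in the disc $|w-1|<1/2$ and satisfy there
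$$
|u_1|\le\delta\le\delta_0,\qquad |u_2|,|u_3|\le10,\qquad |u_2-u_3-(w-1)|\le\delta_0 .
$$
Then $\Delta(u_1,u_2,u_3)$ has exactly two zeros $w',w''$ in $|w-1|<1/4$, counted
with multiplicity, and $|w'-w''|\le 28\sqrt\delta$.
\end{lemma}

\pf
The first assertion follows from (\ref{delta}) and Rouch\'e's theorem, by comparison
with $(w-1)^2$. Put $g=u_2-u_3$. By (\ref{delta}), $|g|\le7\sqrt\delta$ at both zeros.
By Cauchy's inequality, $|g'-1|\le1/2$ for $|w-1|\le1/4$. Hence
$|w'-w''|\le2|g(w')-g(w'')|$.
\qed

We use Hilbert's irreducibility theorem in the following form (see
\cite[Chapter 3]{Se}). If a polynomial in $\Q[b_1,\dots,b_n][x]$ is irreducible over
$\Q(b_1,\dots,b_n)$, then infinitely many specializations of $(b_1,\dots,b_n)$ to
positive integers preserve its degree, its irreducibility and its Galois group.

\begin{lemma}\label{hilbert}
Let $P\in\Q[t,c_1,\dots,c_n][x]$ be irreducible of degree $d$ over
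$\Q(t,c_1,\dots,c_n)$. One can give the $c_i$ fixed positive integer values such that
$P$ is irreducible of degree $d$ over $\Q$ for infinitely many positive integers $t$.
\end{lemma}

\pf
Choose one good specialization $(t_0,c_1,\dots,c_n)$. With these $c_i$, the polynomial
$P$ is irreducible over $\Q(t)$, since by Gauss's lemma a factorization would
specialize at $t_0$. Now apply Hilbert's theorem to the variable $t$.
\qed

If separable integer polynomials of degree $d$ satisfy $H(P)\ll t^h$ and
$\sep(P)\ll t^{-\sigma}$ for a sequence $t\to\infty$, with $h,\sigma>0$, then their
heights tend to infinity. They therefore give the lower bound $\sigma/h$ for the
corresponding exponent.

\section{Proof of Theorem \ref{t1} for even degree: lines in a cubic field}

Let $d=2m+2$ with $m\ge1$. The form
$$
\Phi(X_1,X_2,X_3)=\Delta(X_1^mX_2,\ X_2^mX_3,\ X_3^mX_1)
$$
has degree $d$ and is invariant under cyclic permutations of the variables.

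\begin{lemma}\label{phi}
The form $\Phi$ is irreducible over $\C$.
\end{lemma}

\pf
We have $\Phi(1,y,0)=y^2$, so the Weierstrass polynomial of $\Phi(1,y,z)$ at the origin
has degree $2$ in $y$. With the odd integer $n=m^2-m+1$, we find
$$
\Phi(1,z^mw,z)=z^{2m}\bigl((w-1-z^nw^m)^2-4z^nw^m\bigr).
$$
The last factor has a root $w=1+2z^{n/2}+\cdots$, which is a power series in $z^{1/2}$
but not in $z$. So the Weierstrass polynomial is irreducible. Thus exactly one
irreducible factor of $\Phi$, counted with multiplicity, vanishes at $(1:0:0)$. By
symmetry, the same holds at the other two vertices of the coordinate triangle.

Since $\Phi(X_1,X_2,0)=X_1^{2m}X_2^2$, the curve $\Phi=0$ meets the coordinate lines
only at the vertices. Every irreducible factor has a zero on each of the three lines,
so it vanishes at two vertices at least. Two factors would then share a vertex, which
is impossible.
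\qed

Let $K=\Q(\cos(2\pi/7))$, a real cyclic cubic field with ring of integers $\mathcal O$.
Fix a generator $\tau$ of its Galois group and write $\omega_i=\tau^{i-1}(\omega)$ for
$\omega\in K$. For $\lambda,\mu\in\mathcal O$, the polynomial
$$
P_{\lambda,\mu}(x)=\Phi(\lambda_1x+\mu_1,\ \lambda_2x+\mu_2,\ \lambda_3x+\mu_3)
$$
is invariant under $\tau$, so it lies in $\Z[x]$.

The monodromy group of the general line section of an irreducible complex plane curve
of degree $d$ is the symmetric group $S_d$ \cite[Chapter III, \S1]{ACGH}. Hence, by
Lemma~\ref{phi}, $P_{\lambda,\mu}$ has Galois group $S_d$ when the six coordinates of
$\lambda,\mu$ in an integral basis are indeterminates. By Hilbert's theorem, we can
fix $\lambda,\mu\in\mathcal O$ for which $P_{\lambda,\mu}$ has degree $d$ and Galois
group $S_d$ over $\Q$. By Chebotarev's theorem, we can fix a prime $p$ modulo which it
is irreducible of degree $d$. Clearly $\mu/\lambda\notin\Q$. Fix also $\gamma\in K^*$
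with ${\rm Tr}(\gamma\lambda)={\rm Tr}(\gamma\mu)=0$. Implied constants in this
section may depend on these choices.

Let $a/Q$ be a convergent to $-\mu/\lambda$, and let $a'/Q'$ be the preceding one. Then
$\lambda'=a\lambda+Q\mu$ and $\mu'=a'\lambda+Q'\mu$ form a basis of $\Z\lambda+\Z\mu$, and
$$
\lambda'_1,\ \mu'_1\ll Q^{-1},\qquad \lambda'_i,\ \mu'_i\ll Q\quad(i=2,3).
$$
After exchanging $\lambda'$ and $\mu'$ if necessary, we have $|\lambda_2'|\ge|\mu_2'|$.
The units congruent to $1$ modulo $p$ have finite index in $\mathcal O^*$. By
Dirichlet's unit theorem, there is such a unit $\theta$ with
$$
|\theta_1|\asymp Q^{4/3},\qquad |\theta_2|\asymp|\theta_3|\asymp Q^{-2/3},
$$
and such that $\rho=\gamma_2\theta_3/(\gamma_3\theta_2)$ satisfies $|\rho|\le1/2$. Put
$$
\ell_i(x)=\theta_i(\lambda_i'x+\mu_i'),\qquad
P=P_{\theta\lambda',\theta\mu'}=\Phi(\ell_1,\ell_2,\ell_3).
$$
The coefficients of the $\ell_i$ are $\ll Q^{1/3}$, so $H(P)\ll Q^{d/3}$. Modulo $p$ we
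have $P\equiv P_{\lambda',\mu'}$. As a binary form, $P_{\lambda',\mu'}$ is
${\rm GL}_2(\Z)$-equivalent to $P_{\lambda,\mu}$. Hence $P$ is irreducible of degree
$d$ modulo $p$, and so also over $\Q$.

It remains to find two close roots. Put $y=\ell_2/\ell_1$ and $z=\ell_3/\ell_1$. The
relation $\sum_i\gamma_i\theta_i^{-1}\ell_i=0$ reads
$$
z=z_0-\rho y,\qquad\mbox{where}\quad
z_0=-\frac{\gamma_1\theta_3}{\gamma_3\theta_1},\quad |z_0|\asymp Q^{-2}.
$$
The determinant of $\ell_1,\ell_2$ is
$\pm\theta_1\theta_2(\lambda_1\mu_2-\lambda_2\mu_1)$, of modulus $\asymp Q^{2/3}$.
It follows that $|\theta_2\lambda'_2|\asymp Q^{1/3}$. Thus, on a fixed disc about $y=0$,
the variable $x$ is a M\"obius function of $y$ with derivative $\ll1$.

Substitute $y=z_0^mw$ if $m\ge2$, and $y=z_0w/(1+\rho)$ if $m=1$. Then
$\Phi(1,y,z)=z_0^{2m}\Delta(u_1,u_2,u_3)$, where
$$
(u_1,u_2,u_3)=z_0^{-m}\,(y^mz,\ y,\ z^m).
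$$
On $|w-1|<1/2$ we have $u_1\ll|z_0|^{m^2-m+1}$. If $m\ge2$, then $u_2=w$, and $u_3\to1$
uniformly as $Q\to\infty$. If $m=1$, then $|u_2|\le3$ and $u_2-u_3=w-1$. In both cases
Lemma~\ref{zeros} gives
$$
\sep(P)\ll|z_0|^{m+(m^2-m+1)/2}\asymp Q^{-(m^2+m+1)} .
$$
Therefore
$$
\eirr(d)\ge\frac{3(m^2+m+1)}{d}=\frac{3d}4-\frac32+\frac3d .
$$
\qed

\section{Proof of Theorem \ref{t1} for odd degree: families from a cubic equation}

We first describe a construction that also serves for Theorem~\ref{t2}. Take
$\kappa\in\Q^*$ and polynomials $q,z,y_0,y_1,n_0,n_1\in\Q[t]$ with
$$
\deg q=1,\quad\deg z=2,\quad\deg y_1=3,\quad\deg n_1\le2,\quad\deg y_0,\ \deg n_0\le3 .
$$
Put
$$
Z=x+z,\qquad L=qZ-1,\qquad Y=y_1x+y_0,\qquad N=n_1x+n_0,
$$
and let $T_1,T_2,T_3$ be the roots of
$$
F(T)=T(T-Y)(T-Z)+LNT-\kappa L^3 .
$$
For $m\ge1$ and $A\in\Q[t,x][T]$, set
\begin{equation}\label{P}
P=\Delta\bigl(T_1^mA(T_1),\ T_2^mA(T_2),\ T_3^mA(T_3)\bigr).
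\end{equation}
By symmetry, $P\in\Q[t,x]$. Below, $t\to+\infty$ while all other data are fixed.

For $|x|\le1$ we have $Y,Z,L,N\ll t^3$, hence $T_i\ll t^3$. If $A(T_i)\ll t^h$ for
these $x$, then Cauchy's inequality gives
\begin{equation}\label{height}
H(P)\ll t^{6m+2h}.
\end{equation}

Let $\widehat F(x,T)$ and $\widehat A(x,T)$ be the homogeneous parts of highest degree
in $(x,T)$, and let $a$ be the degree of $\widehat A$. As $x\to\infty$, the ratios
$T_i/x$ tend to the roots $r_i$ of $\widehat F(1,T)$. So $\deg_xP\le2m+2a$, and the
coefficient of $x^{2m+2a}$ is
\begin{equation}\label{lead}
\Delta\bigl(r_1^m\widehat A(1,r_1),\ r_2^m\widehat A(1,r_2),\ r_3^m\widehat A(1,r_3)\bigr).
\end{equation}

The close roots will lie in the disc $\mathcal D=\{x\in\C:|L|\le1/t\}$. Put $\eta=-y_1z$,
so that $|\eta|\asymp t^5$. Uniformly on $\mathcal D$, we have
$$
x\sim-z,\qquad Z\sim1/q,\qquad Y\sim\eta,\qquad N\ll t^4 .
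$$

\begin{lemma}\label{roots}
For large $t$, the roots of $F$ are distinct and holomorphic on $\mathcal D$. They can be
numbered so that, uniformly on $\mathcal D$,
$$
T_1\ll t^{-4}|L|^3,\qquad T_2=Y+L\Bigl(-\frac{N}{Y-Z}+O(t^{-7})\Bigr),\qquad T_3\sim1/q .
$$
\end{lemma}

\pf
The polynomial
$$
-\frac{q^2}{Y}F\Bigl(\frac vq\Bigr)
=v\Bigl(1-\frac{v}{qY}\Bigr)(v-qZ)-\frac{qLN}{Y}\,v+\frac{\kappa q^2L^3}{Y}
$$
tends coefficientwise to $v(v-1)$. So $F$ has simple roots $T_1=o(1/t)$ and $T_3\sim1/q$.
The third root is $T_2=Y+Z-T_1-T_3=Y+O(1/t)$. The remaining estimates follow from
$$
T_1T_2T_3=\kappa L^3,\qquad T_2-Y=\frac{-LN+\kappa L^3/T_2}{T_2-Z},
$$
since $T_2-Z=(Y-Z)(1+O(t^{-6}))$.
\qed

\begin{lemma}\label{close}
Let $B,B'$ be non-zero constants, and let $k,j$ be integers with $j\le6m-2$. Suppose
that, uniformly on $\mathcal D$,
$$
A(T_1)\ll t^k,\qquad A(T_2)=(B'+o(1))\,t^{k-j}L,\qquad A(T_3)\sim Bt^k .
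$$
Then $P$ has two roots $x',x''$, counted with multiplicity, such that
$$
|x'|\asymp|x''|\asymp t^2,\qquad |x'-x''|\ll t^{-(6m+1-j)(3m+2)/2}.
$$
\end{lemma}

\pf
Put $L_0=Bt^j/(B'q^m\eta^m)$, so that $|L_0|\asymp t^{j-6m}$, and define $w$ by $L=L_0w$.
For large $t$, the disc $|w-1|<1/2$ corresponds to a part of $\mathcal D$. Let
$u_i=q^mT_i^mA(T_i)/(Bt^k)$. By Lemma~\ref{roots}, uniformly on this disc,
$$
u_1\ll(|L_0|/t)^{3m},\qquad u_2\to w,\qquad u_3\to1 .
$$
Since $dx/dw=L_0/q$, Lemma~\ref{zeros} gives $|x'-x''|\ll(|L_0|/t)^{1+3m/2}$.
\qed

Now let $d=2m+1$ with $m\ge2$. We take $q=t$, $z=t^2$ and
$$
Y=(\kappa t^3+1)x+c_1,\qquad N=\kappa t^2x+c_2t^3,\qquad A=t(T-Y)+L .
$$
For the moment $\kappa,c_1,c_2$ are indeterminates, so that
$P\in\Z[t,\kappa,c_1,c_2,x]$.

\medskip\noindent{\it The degree.}
Here
$$
\widehat F=(T-x)^2(T-\kappa t^3x),\qquad \widehat A=t(T-\kappa t^3x).
$$
Since $\Delta(v,v,0)=0$, the coefficient (\ref{lead}) vanishes, and $\deg_xP\le2m+1$.

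To see that equality holds, put $\kappa=0$. Then the roots of $F$ are $0,T',T''$, with
$T'\sim T''\sim x$ as $x\to\infty$, and $A=t(T-b)$ with $b$ independent of $x$. Thus
$$
P=t^2\bigl((Y-Z)^2-4LN\bigr)
\Bigl(\frac{T'^{\,m}(T'-b)-T''^{\,m}(T''-b)}{T'-T''}\Bigr)^2 .
$$
The first bracket has degree $1$ in $x$, and the second has leading term $(m+1)x^m$.
Hence $\deg_xP=d$.

\medskip\noindent{\it Irreducibility.}
In this paragraph, first regard $T_1,T_2,T_3,b$ as independent variables, and let
$s_1,s_2,s_3$ be the elementary symmetric functions of the $T_i$. With the vectors
$U=(T_i^{m+1})_i$ and $V=(T_i^m)_i$, put $\Psi=\Delta(U-bV)$. We claim that $\Psi$ is
irreducible in $\Q(t)[s_1,s_2,s_3,b]$.

It is quadratic in $b$. Its three coefficients vanish together only if $U$ and $V$ are
linearly dependent, that is, only if all non-zero $T_i$ are equal. This locus has
codimension two, so the coefficients have no common factor. If $W=U\times V$, the
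discriminant of $\Psi$ in $b$ is
$$
-16(W_1W_2+W_2W_3+W_3W_1)=16\,s_3^m\sum_{\rm cyclic}T_1^m(T_1-T_2)(T_1-T_3).
$$
The coefficient of the lowest power of $T_3$ in this polynomial is
$$
16(T_1T_2)^m(T_1-T_2)(T_1^{m+1}-T_2^{m+1}),
$$
which has a simple linear factor over $\C$. So the discriminant is not a square, and
the claim follows.

In our family $P=t^2\Psi$, with
$$
b=Y-L/t,\qquad s_1=Y+Z,\qquad s_2=YZ+LN,\qquad s_3=\kappa L^3 .
$$
From $s_1-b=(2L+1)/t$ we recover $L$, $x$, $Z$ and $Y$. After inverting $L$, we also
recover $\kappa$, $N$, $c_1$ and $c_2$. Hence
$$
\Q(t)[x,\kappa,c_1,c_2][1/L]=\Q(t)[s_1,s_2,s_3,b][1/L],
$$
and $P$ is irreducible in this ring. Moreover $L$ does not divide $P$, because
$P\equiv t^2Z^{2m}(Z-Y)^2$ modulo $L$. So $P$ is irreducible in
$\Q(t)[x,\kappa,c_1,c_2]$. By Gauss's lemma and Lemma~\ref{hilbert}, we can fix positive
integers $\kappa,c_1,c_2$ such that $P$ is irreducible of degree $d$ for infinitely many
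positive integers $t$.

\medskip\noindent{\it The close roots.}
On $\mathcal D$, both $A(T_1)$ and $A(T_3)$ are $\sim-tY\sim\kappa t^6$. Since
$Y-Z-tN=c_1-t^2-c_2t^4$, Lemma~\ref{roots} gives
$$
A(T_2)=L\Bigl(\frac{Y-Z-tN}{Y-Z}+O(t^{-6})\Bigr)=\Bigl(\frac{c_2}{\kappa}+o(1)\Bigr)t^{-1}L .
$$
Lemma~\ref{close} applies with $k=6$ and $j=7$, and yields $|x'-x''|\ll t^{-(9m^2-3m-6)}$.
As $|x'x''|\asymp t^4$, the reciprocal polynomial of $P$ has two roots at distance
$\ll t^{-(9m^2-3m-2)}$. It is irreducible of degree $d$, and its height is $\ll t^{6m+8}$
by (\ref{height}) with $h=4$. Therefore
$$
\eirr(d)\ge\frac{9m^2-3m-2}{6m+8}=\frac{3d}4-\frac{13}4+\frac{18}{3d+5}.
$$
This finishes the proof of Theorem~\ref{t1}.
\qed

\section{Proof of Theorem \ref{t2}: monic families}

We use (\ref{P}) again. This time the behaviour of $F$ at $x=\infty$ makes $P$ monic,
and a double root of $F$ at $x=0$ lets us change the parity of the degree. Take
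$$
q=1+6t,\qquad z=(1-3t)^2,\qquad \kappa=-4/27^3,\qquad y_1=\kappa q^3,\qquad n_1=\kappa q^2,
$$
$$
y_0=3t^2-4t^3,\qquad n_0=(3-20t+35t^2-14t^3)/27 .
$$
Let $l=qz-1=27t^2(2t-1)$ be the value of $L$ at $x=0$. Put $\alpha=2t^3$ and
$\beta=(1-2t)^3$. Expanding, we find
\begin{align*}
y_0+z&=1-6t+12t^2-4t^3=2\alpha+\beta,\\
y_0z+ln_0&=4t^3-24t^4+48t^5-28t^6=\alpha^2+2\alpha\beta,\\
\kappa l^3&=4t^6(1-2t)^3=\alpha^2\beta .
\end{align*}
Set $G=T(T-Y)+LN$ and $E=l(T-Y)-(\beta-y_0)L$. Then
\begin{equation}\label{zero}
F=(T-\alpha)^2(T-\beta)\quad\mbox{and}\quad E=l(T-\beta)\qquad\mbox{at $x=0$}.
\end{equation}
Let $m\ge1$ and $A=A_0+c_1A_1+c_2A_2$, where $c_1,c_2$ are indeterminates and
$$
(A_0,A_1,A_2)=
\begin{cases}
(G,\ T-Y,\ t^3L)&\mbox{if $d=2m+4$},\\
(xG,\ E,\ t^3xL)&\mbox{if $d=2m+5$}.
\end{cases}
$$
With the vectors $V_j=(T_i^mA_j(T_i))_{i}$, we have $P=\Delta(V_0+c_1V_1+c_2V_2)$.

\medskip\noindent{\it The degree and the leading coefficient.}
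We have
$$
\widehat G=T^2-\kappa q^3xT+\kappa q^3x^2,\qquad \widehat F=(T-x)\widehat G,\qquad
\widehat G(1,1)=1 .
$$
So the coefficient (\ref{lead}) equals $\Delta(1,0,0)=1$. Thus $P$ is monic in $x$, of
degree $2m+4$ in the even case and $2m+6$ in the odd case. In the odd case,
(\ref{zero}) shows that at $x=0$ we have $V_0=V_2=0$ and, for a suitable order of the
roots, $V_1=(v,v,0)$ with $v=l\alpha^m(\alpha-\beta)$. Hence $x$ divides $P$.

Put $R=P$ for even $d$ and $R=P/x$ for odd $d$. Then $R$ is monic of degree $d$.

\medskip\noindent{\it Irreducibility.}
Over $\Q(t,x)$, the roots $T_i$ are non-zero, and they are distinct by
Lemma~\ref{roots}. The polynomials $A_0,A_1,A_2$ have degrees $2,1,0$ in $T$. So
$V_0,V_1,V_2$ are linearly independent, and $R=0$ is a non-degenerate conic in the
variables $c_1,c_2$. Therefore $R$ is irreducible in $\Q(t,x)[c_1,c_2]$.

To obtain irreducibility in $\Q(t)[x,c_1,c_2]$, we must show that $R$ does not vanish
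identically in $c_1,c_2$ at any value $x=\xi$ algebraic over $\Q(t)$. There are three
cases.

Suppose that $d$ is odd and $\xi=0$. The coefficient of $c_1c_2$ in $R$ is then
$$
2t^3l\,\langle(v,v,0),(\alpha^m,\alpha^m,\beta^m)\rangle=-4t^3lv\beta^m\ne0 .
$$

Suppose that $L(\xi)=0$. The roots of $F$ are then $0,Y,Z$, and $A(Y)=0$. So
$P=Z^{2m}A(Z)^2$. Here $Z=1/q$, while $Y$ has degree $5$ in $t$. The coefficient of
$c_1$ in $A(Z)$ is $Z-Y$ or $l(Z-Y)$, which is not zero.

In the remaining case the $T_i$ are non-zero, and $V_2$ is a non-zero multiple of
$(T_i^m)_i$. If $P$ vanished identically, then $\Delta$ would vanish on the span of
$V_1$ and $V_2$, so $V_1$ would be a multiple of $V_2$. Since $A_1$ has degree $1$ in
$T$, this forces $T_1=T_2=T_3$. But then $\Delta(V_2)\ne0$, because $\Delta(1,1,1)=-3$.
This is a contradiction.

By Lemma~\ref{hilbert}, we can now fix positive integers $c_1,c_2$ such that $R$ is
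irreducible over $\Q$ for infinitely many positive integers $t$. Let $D$ be a common
denominator of the coefficients of $R\in\Q[t,x]$. For these $t$, the polynomial
$D^dR(x/D)$ is monic, irreducible and integral. Its height is $\ll t^{6m+12}$, by
(\ref{height}) with $h=6$.

\medskip\noindent{\it The close roots.}
At a root of $F$ we have $(T-Z)G=\kappa L^3-LNZ$. Together with Lemma~\ref{roots}, this
gives on $\mathcal D$
$$
G(T_1),\ G(T_3)\ll t^4,\qquad G(T_2)\ll t^{-2}|L|,\qquad
T_2-Y\ll t^{-1}|L|,\qquad E(T_2)\ll t^3|L| .
$$

For even $d$, it follows that $A(T_1)\sim A(T_3)\sim-c_1\eta$ and
$A(T_2)=(c_2+o(1))t^3L$. Lemma~\ref{close}, with $k=5$ and $j=2$, gives
$$
\eirr^*(d)\ge\frac{(6m-1)(3m+2)}{2(6m+12)}>\frac{3m}2-\frac94=\frac{3d-21}4 .
$$

For odd $d$, we get $A(T_1)\sim A(T_3)\sim-c_1l\eta$ and $A(T_2)=(-9c_2+o(1))t^5L$.
Lemma~\ref{close} applies with $k=8$ and $j=3$. The two roots it provides are non-zero,
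so they are roots of $R$. Hence
$$
\eirr^*(d)\ge\frac{(3m-1)(3m+2)}{6m+12}>\frac{3m}2-\frac52=\frac{3d-25}4 .
$$
\qed

\section{Proof of Theorem \ref{t3}: uniformity in the degree}

Fix an odd integer $m\ge3$. For integers $r\ge2$ and $t\ge4$, define $P\in\Z[x]$ by
(\ref{P}), now with
$$
L=t(x+x^r)-1,\qquad Z=tx^2-x+x^r,
$$
$$
F=T(T-t)(T-Z)-L^3,\qquad A=T-t+L .
$$
The roots of $F$ grow at most like $|x|^r$ as $x\to\infty$, so $\deg P\le(2m+2)r$. For
$|x|\le1$ we have $|L|,|Z|\le3t$, hence $|P(x)|\le(Ct)^{2m+2}$ with an absolute constant
$C$. This bounds both the height and the Mahler measure of $P$.

The estimates below hold as $t\to\infty$, uniformly in $r$. Let $\xi\in(0,1/t)$ be the
positive root of $L$. The identity
$$
Z=(x-x^r)L+tx^{2r}
$$
shows that $\zeta=Z(\xi)$ satisfies $0<\zeta<t^{1-2r}$. For $|x|\le2/t$ we have
$L'\sim t$ and $Z'\ll1$. So, for $x=\xi-(\zeta/t)^mw$ with $|w-1|<1/2$,
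$$
L\sim-t(\zeta/t)^mw,\qquad Z\sim\zeta .
$$
The polynomial $-F(\zeta v)/(t\zeta^2)$ tends to $v(v-1)$. As in Lemma~\ref{roots}, we
deduce that the roots of $F$ are holomorphic in $w$ and satisfy
$$
T_1\sim\frac{L^3}{t\zeta},\qquad T_2-t\sim\frac{L^3}{t^2},\qquad T_3\sim\zeta .
$$
Thus the functions $u_i=-T_i^mA(T_i)/(t\zeta^m)$ satisfy
$$
u_1\sim\Bigl(\frac{L^3}{t\zeta^2}\Bigr)^m\ll\zeta^{m(3m-2)},\qquad u_2\to w,\qquad u_3\to1 .
$$
By Lemma~\ref{zeros}, once $t$ is large in terms of $m$, the polynomial $P$ has exactly
two roots with $|w-1|<1/4$. Their distance is $\ll t^{-m}\zeta^{3m^2/2}$, hence at most
$t^{-3m^2(2r-1)/2}$.

For real $w$, the $T_i$ are real because their moduli are distinct. Then $u_2,u_3>0$,
and $u_1<0$ because $L<0$ and $m$ is odd. So $P>0$ there, by (\ref{delta}). The two roots
are therefore non-real and complex conjugate; call them $\alpha$ and $\overline\alpha$.

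Given $d$ and $H$, take $r=\lfloor d/(2m+2)\rfloor$ and
$t=\lfloor H^{1/(2m+2)}/C\rfloor$. Then $P$ has degree at most $d$, its height and Mahler
measure are at most $H$, and
$$
-\log|\alpha-\overline\alpha|\ge\Bigl(\frac{3m^2}{4(m+1)^2}-o(1)\Bigr)d\log H
\qquad\mbox{as $\min(d,H)\to\infty$}.
$$
Choosing $m$ large in terms of $\varepsilon$ proves the theorem.
\qed

\end{document}
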